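\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\MSp}{\mathit{MSp}}
\newcommand{\BQ}{\mathit{BQ}}
\newcommand{\HP}{\mathbb{H}\mathrm{P}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Sph}{Sph}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\title{A Brown--Peterson splitting of symplectic cobordism at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

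\begin{document}

\begin{abstract}
We decompose the $2$-local symplectic cobordism spectrum $\MSp$ into
indecomposable summands. All of them are suspensions of a single
spectrum $\BQ$, and they are indexed by a basis for the image of
symplectic cobordism in unoriented cobordism. The spectrum $\BQ$ is the
unique core of $\MSp$. It is a commutative ring spectrum and a
multiplicative quotient of $\MSp$, although no multiplicative idempotent
splits it off. As an application, a stably symplectic manifold with a
non-zero Stiefel--Whitney number is never a zero divisor in the
symplectic cobordism ring.
\end{abstract}

\maketitle

\section*{Introduction}

In this paper we solve the splitting problem for the symplectic Thom
spectrum $\MSp$ at the prime~$2$. The corresponding problems for the
other classical Thom spectra were settled long ago: by Thom and Wall for
$MO$ and $MSO$ (see~\cite{Stong}), by Brown and Peterson~\cite{BP} and
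Quillen~\cite{Quillen} for $MU$, by Anderson, Brown and
Peterson~\cite{ABP} for $M\mathit{Spin}$, and by
Pengelley~\cite{Pengelley} for $MSU$. At an odd prime $\MSp$ is a wedge
of suspensions of $BP$. At the prime~$2$ its homotopy groups are
unknown, in spite of extensive calculations such as
\cite{Ray,Kochman,Botvinnik}. Baker, Gilmour and
Reinhard~\cite[section~5]{BGR} observed that $\MSp_{(2)}$ is not minimal
atomic as a spectrum, but to our knowledge neither its indecomposable
summands nor its cores, in the sense of Hu, Kriz and May~\cite{HKM},
have been identified.

Our main result, Theorem~\ref{thm:main}, provides an indecomposable
commutative ring spectrum $\BQ$ and an equivalence
\[
\MSp_{(2)}\simeq
\BQ\vee\Sigma^{32}\BQ\vee\Sigma^{48}\BQ\vee(\Sigma^{64}\BQ)^{\vee2}
\vee(\Sigma^{80}\BQ)^{\vee3}\vee(\Sigma^{96}\BQ)^{\vee4}\vee\cdots.
\]
The summands correspond to the monomials in a polynomial ring, namely
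the image of $\pi_*\MSp$ in the unoriented cobordism ring $\N_*$. We
also determine the mod~$2$ homology of $\BQ$ and describe how its cells
are attached.

The argument needs no knowledge of the homotopy groups. Its central
step is a Whitehead theorem for retracts of wedges of suspensions of
$\MSp$, in which homology is replaced by its subspace of spherical
classes. The use of skeletal induction and of the mod~$p$ Hurewicz
homomorphism in this kind of problem comes from Priddy~\cite{Priddy},
Hu, Kriz and May~\cite{HKM}, and Baker and May~\cite{BM}; for an earlier
general treatment of splittings of ring spectra, see
Boardman~\cite{Boardman}. Results of Roush~\cite{Roush},
Floyd~\cite{Floyd} and Kochman~\cite{Kochman} on the image of
$\pi_*\MSp$ in $\N_*$ are used only in the last section.

We work in the $p$-local stable homotopy category, with sphere spectrum
$S$, and write $H_*(-)$ for homology with coefficients in $\F_p$. Ring
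spectra and module spectra are associative and unital up to homotopy,
and commutativity is also meant up to homotopy. A spectrum has
\emph{finite type} if it is bounded below and its homotopy groups are
finitely generated over $\Z_{(p)}$.

\section{Recollections on cores and orientations}\label{sec:recall}

For a spectrum $X$, the graded vector space of \emph{spherical classes}
is
\[
\Sph_*(X)=\im\bigl(h\colon\pi_*X\lra H_*(X)\bigr).
\]
This functor takes wedges to direct sums. By the Hurewicz theorem and
Nakayama's lemma, a spectrum $X$ of finite type with $\Sph_*(X)=0$ is
contractible.

Every spectrum $X$ of finite type has a \emph{minimal} $p$-local CW
structure, with finitely many cells in each dimension and with cellular
boundary maps that vanish mod~$p$; see~\cite[theorem~3.3]{BM}. Skeleta
$X^n$ always refer to such a structure. Thus $H_k(X^n)\lra H_k(X)$ is an
isomorphism for $k\leq n$, and $H_k(X^n)=0$ for $k>n$.

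Fix a connective commutative ring spectrum $E$ of finite type, with
product $\mu$, whose unit $\eta\colon S\lra E$ is an isomorphism on
$\pi_0$. A connective spectrum $B$ with $\pi_0B\cong\Z_{(p)}$ is
\emph{atomic} if each self map which is an isomorphism on $\pi_0$ is an
equivalence.

\begin{theorem}[Hu, Kriz and May {\cite[section~1]{HKM}}]\label{thm:HKM}
There are an atomic spectrum $B$ and a map $j\colon B\lra E$ which is an
isomorphism on $\pi_0$ and a monomorphism on all homotopy groups.
\end{theorem}

We call any such map a \emph{core} of $E$. In~\cite{HKM} the domain of a
core is required to be a nuclear complex, which implies that it is
atomic; our statements therefore apply to cores in that sense too.
Notice that $B$ has finite type, and that there is a unique
$\iota\colon S\lra B$ with $j\iota=\eta$. The cores of a general
spectrum need not be equivalent to each other, nor need they be
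retracts.

The ring maps $E\lra H\Z_{(p)}\lra H\F_p$ give a natural homomorphism
$E_*(X)\lra H_*(X)$.

\begin{definition}
A spectrum $X$ is \emph{$E$-free} if it has finite type and
$E_*(X)\lra H_*(X)$ is surjective.
\end{definition}

Spheres are $E$-free, and the property passes to suspensions, retracts,
smash products and wedges of finite type. It also passes to skeleta,
because $E_k(X^n)\lra E_k(X)$ is surjective for $k\leq n$. The name is
explained by the following standard fact; compare~\cite{Adams}.

\begin{lemma}\label{lem:UCT}
Let $X$ be $E$-free.
\begin{enumerate}
\item[(a)] Homogeneous elements of $E_*(X)$ which lift a basis of
$H_*(X)$ form a basis of $E_*(X)$ over $E_*$.
\item[(b)] For every $E$-module spectrum $M$, the natural map
$[X,M]\lra\Hom_{E_*}(E_*(X),\pi_*M)$ is a bijection.
\end{enumerate}
\end{lemma}
\begin{proof}
Reduction $H_*(X;\Z_{(p)})\lra H_*(X)$ is surjective, so
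$H_*(X;\Z_{(p)})$ is torsion free, and hence free. By Nakayama's lemma
the given elements map to a basis of it. The Atiyah--Hirzebruch spectral
sequence
\[
H_*(X;\Z_{(p)})\otimes E_*\Longrightarrow E_*(X)
\]
is a spectral sequence of $E_*$-modules whose bottom row consists of
permanent cycles. Therefore it collapses, and (a) follows.

By (a) there is an equivalence of $E$-module spectra
$E\wedge W\simeq E\wedge X$, where $W$ is a wedge of spheres. Maps
$X\lra M$ correspond bijectively to maps of module spectra
$E\wedge X\lra M$, and likewise for $W$. This reduces (b) to the case of
$W$, where it is clear.
\end{proof}

\section{A Whitehead theorem for spherical classes}\label{sec:Whitehead}

From now on we assume that \emph{$E$ is itself $E$-free}.

\begin{definition}
A spectrum is \emph{$E$-injective} if it is a retract of an $E$-module
spectrum. It is \emph{$E$-split} if it is both $E$-free and
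$E$-injective.
\end{definition}

If $X$ is $E$-injective then the unit map $X\lra E\wedge X$ has a left
inverse. So by Lemma~\ref{lem:UCT}, the $E$-split spectra are precisely
the retracts of finite type wedges of suspensions of $E$. The maps
between them which we consider are arbitrary maps of spectra.

\begin{proposition}\label{prop:extend}
Let $f\colon X\lra Y$ be a map of $E$-free spectra which is injective on
$H_*(-)$. Then every map from $X$ to an $E$-injective spectrum factors
through $f$.
\end{proposition}
\begin{proof}
We may assume that the target is an $E$-module spectrum. Lift a basis of
$H_*(X)$ to $E_*(X)$. The images of these elements in $E_*(Y)$ can be
completed to a family lifting a basis of $H_*(Y)$. By
Lemma~\ref{lem:UCT}(a), $E_*(f)$ is therefore a split monomorphism of
$E_*$-modules. Now apply Lemma~\ref{lem:UCT}(b).
\end{proof}

The next result is the main step. It shows that a homology class of
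least degree in the kernel of a map has to be spherical.

\begin{proposition}\label{prop:mono}
Let $X$ be $E$-split and let $Y$ be $E$-free. The following conditions
on a map $f\colon X\lra Y$ are equivalent:
\begin{enumerate}
\item[(a)] $f_*$ is injective on $\Sph_*(X)$;
\item[(b)] $f_*$ is injective on $H_*(X)$;
\item[(c)] $f$ has a left inverse.
\end{enumerate}
\end{proposition}
\begin{proof}
Clearly (c) implies (a). To see that (b) implies (c), apply
Proposition~\ref{prop:extend} to the identity of $X$.

Assume (a). Since $X$ is bounded below, we may prove (b) by induction on
the degree. Suppose that $f_*$ is injective on $H_k(X)$ for $k<n$, and
consider the cofibre sequence
\[
X^{n-1}\xrightarrow{\ i\ }X\xrightarrow{\ c\ }X/X^{n-1}.
\]
The map $fi$ has $E$-free source and target and is injective on
homology. As $X$ is $E$-injective, Proposition~\ref{prop:extend} gives
$g\colon Y\lra X$ with $gfi=i$. Hence
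\[
1-gf=dc
\]
for some $d\colon X/X^{n-1}\lra X$. If $z\in H_n(X)$ satisfies
$f_*z=0$, then $z=d_*c_*z$. But $X/X^{n-1}$ is $(n-1)$-connected, so
$c_*z$ is spherical. Thus $z$ is spherical, and $z=0$ by (a).
\end{proof}

\begin{theorem}\label{thm:Whitehead}
A map of $E$-split spectra is an equivalence if and only if it induces
an isomorphism on $\Sph_*(-)$.
\end{theorem}
\begin{proof}
Let $f\colon X\lra Y$ induce an isomorphism on spherical classes. By
Proposition~\ref{prop:mono}, $f$ is the inclusion of a summand in a
decomposition $Y\simeq X\vee C$. Then $C$ has finite type and
$\Sph_*(C)=0$, so $C$ is contractible. The converse is clear.
\end{proof}

\section{The core and the classification of $E$-split spectra}
\label{sec:core}

We first show that a core of $E$ receives a map from $E$. For $E=MU$
this is done in~\cite{Priddy,HKM} using the vanishing of odd homotopy
groups; here Proposition~\ref{prop:extend} takes its place.

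\begin{lemma}\label{lem:back}
Let $u\colon T\lra E$ be injective on homotopy groups. Then every map
$S\lra T$ factors through $\eta\colon S\lra E$.
\end{lemma}
\begin{proof}
We may identify the inclusion of the $0$-skeleton of $E$ with $\eta$.
Suppose that the given map has been extended to $g_n\colon E^n\lra T$,
and let $\alpha\colon J\lra E^n$ attach the $(n+1)$-cells, where $J$ is
a wedge of $n$-spheres. By Proposition~\ref{prop:extend}, $ug_n$ extends
over $E^{n+1}$, so $ug_n\alpha=0$. Since $u$ is injective on $\pi_n$, we
get $g_n\alpha=0$. Thus $g_n$ extends over $E^{n+1}$. These extensions
give a map on the homotopy colimit $E$ of the skeleta.
\end{proof}

\begin{theorem}\label{thm:core}
Every core $j\colon B\lra E$ has a left inverse. The spectrum $B$ is
$E$-split, and
\[
\Sph_n(B)=
\begin{cases}
\F_p&\text{if $n=0$},\\
0&\text{otherwise}.
\end{cases}
\]
\end{theorem}
\begin{proof}
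Lemma~\ref{lem:back} gives $r\colon E\lra B$ with $r\eta=\iota$. The
composite $rj$ is the identity on $\pi_0$, hence an equivalence because
$B$ is atomic. So $j$ has a left inverse and $B$ is $E$-split.

The description of $\Sph_n(B)$ is clear for $n\leq0$. Suppose that
$n>0$ and that $a\colon S^n\lra B$ has $h(a)\neq0$. Both $a$ and
$\Sigma^n\iota\colon S^n\lra\Sigma^nB$ are then injective on homology,
and both have $E$-split targets. By Proposition~\ref{prop:extend}, each
factors through the other. Thus there are maps
\[
B\xrightarrow{\ t\ }\Sigma^nB\xrightarrow{\ s\ }B
\]
with $sta=a$. Since $\pi_0\Sigma^nB=0$, the map $1-st$ is the identity
on $\pi_0B$, so it is an equivalence. As it annihilates $a\neq0$, we
have a contradiction.
\end{proof}

Fix a core $j\colon B\lra E$.

\begin{theorem}\label{thm:classify}
Let $X$ be $E$-split, and choose elements
$a_\lambda\in\pi_{n_\lambda}X$ whose Hurewicz images form a basis of
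$\Sph_*(X)$. Then each $a_\lambda$ extends along
$\Sigma^{n_\lambda}\iota$ to a map $\Sigma^{n_\lambda}B\lra X$, and any
choice of extensions gives an equivalence
\[
\bigvee_\lambda\Sigma^{n_\lambda}B\xrightarrow{\ \simeq\ }X.
\]
\end{theorem}
\begin{proof}
The extensions exist by Proposition~\ref{prop:extend}. The wedge has
finite type, so it is $E$-split. By Theorem~\ref{thm:core}, the bottom
classes of its summands form a basis for its spherical classes. These
map to the $h(a_\lambda)$, so Theorem~\ref{thm:Whitehead} applies.
\end{proof}

Following~\cite{BM}, an atomic spectrum is \emph{minimal atomic} if
every map into it from an atomic spectrum which is an isomorphism on
$\pi_0$ and injective on $\pi_*$ is an equivalence.

\begin{corollary}\label{cor:unique}
The indecomposable $E$-split spectra are the suspensions of $B$. In any
decomposition of an $E$-split spectrum $X$ as a wedge of indecomposable
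spectra, $\Sigma^nB$ occurs exactly $\dim\Sph_n(X)$ times, and nothing
else occurs. Moreover $B$ is minimal atomic, and the domain of every
core of $E$ is equivalent to $B$.
\end{corollary}
\begin{proof}
Since $\Sph_*(B)$ is one dimensional, $B$ is indecomposable. Retracts of
$E$-split spectra are $E$-split, so the first two statements follow from
Theorem~\ref{thm:classify} and the additivity of $\Sph_*$. If $B'\lra E$
is a core, Theorems~\ref{thm:core} and~\ref{thm:classify} give
$B'\simeq B$. Finally, let $B'$ be atomic and let $f\colon B'\lra B$ be
an isomorphism on $\pi_0$ and injective on $\pi_*$. Then $jf$ is a core,
so $f$ is an equivalence by Theorems~\ref{thm:core}
and~\ref{thm:Whitehead}.
\end{proof}

There is also a description of $B$ which does not mention a map to $E$.
It generalises Priddy's construction of $BP$~\cite{Priddy}.

\begin{proposition}\label{prop:cells}
Put $X_0=S$, and form $X_{n+1}$ from $X_n$ by attaching $(n+1)$-cells
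along a minimal set of generators for the kernel of the Hurewicz
homomorphism $\pi_nX_n\lra E_n(X_n)$. Then $\bigcup_nX_n\simeq B$.
\end{proposition}
\begin{proof}
Let $\alpha\colon J\lra B^n$ attach the $(n+1)$-cells of $B$. The image
of $\alpha_*\colon\pi_nJ\lra\pi_nB^n$ is the kernel of
$\pi_nB^n\lra\pi_nB$. Now $\pi_nB\lra E_n(B)$ is injective because $B$
is $E$-injective, and $E_n(B^n)\lra E_n(B)$ is injective by the proof of
Proposition~\ref{prop:extend}. So the image of $\alpha_*$ is the kernel
of $\pi_nB^n\lra E_n(B^n)$.

An element of $\ker\alpha_*$ is the boundary of some
$w\in\pi_{n+1}B^{n+1}$. Under the identification
$\pi_nJ\otimes\F_p\cong H_{n+1}(B)$, its reduction is the Hurewicz image
of $w$, which vanishes by Theorem~\ref{thm:core}. Hence
$\ker\alpha_*\subseteq p\,\pi_nJ$, so the components of $\alpha$ form a
minimal set of generators of $\im\alpha_*$. Two such sets differ by an
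automorphism of $J$. Induction now gives compatible equivalences
$X_n\simeq B^n$.
\end{proof}

\section{A product on the core}\label{sec:product}

In this section we assume in addition that \emph{$H_*(E)$ is a
polynomial algebra on generators of even degree}. For $y\in\pi_nE$ we
also write $y\colon\Sigma^nE\lra E$ for multiplication by $y$, and we
omit suspensions of maps from the notation. The map
$yj\colon\Sigma^nB\lra E$ extends $y\colon S^n\lra E$. So
Theorem~\ref{thm:classify} shows that
\begin{equation}\label{eq:free}
\Sph_*(E)\otimes H_*(B)\lra H_*(E),\qquad
z\otimes b\longmapsto z\cdot j_*b,
\end{equation}
is an isomorphism. In particular, $H_*(E)$ is free over its subalgebra
$\Sph_*(E)$.

The following fact is classical for finitely many variables. We adapt
the usual homological proof to allow infinitely many.

\begin{lemma}\label{lem:poly}
Let $P$ be a connected graded polynomial algebra over a field $k$,
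finite dimensional in each degree. If $P$ is free over a graded
subalgebra $A$, then $A$ is a polynomial algebra.
\end{lemma}
\begin{proof}
Say that a connected graded commutative $k$-algebra $R$ has property (F)
if $\bigoplus_s\Tor^R_s(M,k)$ is finite dimensional for every finitely
presented graded $R$-module $M$. By the theory of minimal resolutions,
this means that each such $M$ has a finite resolution by finitely
generated free modules.

A finitely presented $P$-module is extended from a subalgebra generated
by finitely many of the variables, so $P$ has (F) by Hilbert's syzygy
theorem. Since $\Tor^A_*(M,k)\cong\Tor^P_*(P\otimes_AM,k)$, the algebra
$A$ has (F) too.

Let $R$ have (F), let $\m$ be its augmentation ideal, and let
$a\in\m\setminus\m^2$ be homogeneous. We claim that $a$ is not a zero
divisor and that $\bar R=R/(a)$ has (F). By a theorem of
Vasconcelos~\cite{Vasconcelos}, if a module over a commutative ring has
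a finite resolution by finitely generated free modules, then its
annihilator either is zero or has zero annihilator. Applied to $R/(a)$,
this proves the first assertion.

For the second, let $M$ be a finitely presented graded $\bar R$-module;
it is also finitely presented over $R$. Because $a$ acts injectively on
$R$ and on $\m$, we have
\[
\Tor^{\bar R}_s(M,\m/a\m)\cong\Tor^R_s(M,\m)\cong\Tor^R_{s+1}(M,k)
\qquad(s\geq1).
\]
The class of $a$ spans a shifted copy of $k$ in $\m/a\m$. This is a
direct summand as an $\bar R$-module, since it maps non-trivially to
$\m/\m^2$. Hence $\bigoplus_{s\geq1}\Tor^{\bar R}_s(M,k)$ is finite
dimensional. So is $M\otimes_{\bar R}k$, and the claim follows.

Applying the claim repeatedly, we find that a minimal sequence
$a_1,a_2,\ldots$ of homogeneous algebra generators of $A$ is regular.
Thus $A$ has Poincar\'e series $\prod_i(1-t^{|a_i|})^{-1}$, and the
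$a_i$ are algebraically independent.
\end{proof}

We can therefore choose elements $x_i\in\pi_*E$, of positive even
degree, whose Hurewicz images are polynomial generators of $\Sph_*(E)$.
Write $x^\alpha$ for the monomials in the $x_i$, and $|\alpha|$ for
their degrees.

\begin{theorem}\label{thm:ring}
For any such choice of the $x_i$, the following hold.
\begin{enumerate}
\item[(a)] The maps $x^\alpha j$ give an equivalence
$\Phi\colon\bigvee_\alpha\Sigma^{|\alpha|}B\lra E$.
\item[(b)] Let $q\colon E\lra B$ be the component of $\Phi^{-1}$ with
$\alpha=0$. There is a unique ring spectrum structure on $B$ for which
$q$ is a ring map, and it is commutative.
\item[(c)] For every spectrum $X$ there is a natural isomorphism of
$\Z_{(p)}[x_i]$-modules
\[
\Z_{(p)}[x_i]\otimes B_*(X)\cong E_*(X),
\]
and $q$ identifies $B_*(X)$ with $E_*(X)/\sum_ix_iE_*(X)$. Similarly,
$q$ identifies $H_*(B)$ with $H_*(E)/(h(x_i))$ as a comodule algebra
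over the dual Steenrod algebra.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (a) is a case of Theorem~\ref{thm:classify}. By the definition of
$q$, we have $qj=1$ and $qx^\alpha j=0$ for $\alpha\neq0$. It follows
that
\begin{equation}\label{eq:kill}
qx^\beta=0\colon\Sigma^{|\beta|}E\lra B\qquad(\beta\neq0),
\end{equation}
because the restriction of this map to the summand indexed by $\alpha$
is $qx^{\alpha+\beta}j=0$.

Define $\mu_B=q\mu(j\wedge j)$. We claim that
\begin{equation}\label{eq:mult}
q\mu=\mu_B(q\wedge q)\colon E\wedge E\lra B.
\end{equation}
By means of $\Phi\wedge\Phi$, the domain is a wedge of spectra
$\Sigma^{|\alpha|+|\beta|}B\wedge B$, and it suffices to check the
equation on each of them. As $E$ is associative and commutative, the
left hand side restricts to $qx^{\alpha+\beta}\mu(j\wedge j)$. This is
$\mu_B$ if $\alpha=\beta=0$, and otherwise it is zero
by~\eqref{eq:kill}. The right hand side restricts to
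$\mu_B(qx^\alpha j\wedge qx^\beta j)$, which has the same description.
This proves~\eqref{eq:mult}.

Take $q\eta=\iota$ as the unit. By~\eqref{eq:mult}, the unit,
commutativity and associativity laws for $\mu_B$ hold after
precomposition with $q$, $q\wedge q$ and $q\wedge q\wedge q$
respectively. These maps are split epimorphisms, so the laws hold. For
the same reason, \eqref{eq:mult} determines $\mu_B$. This proves (b).

For (c), apply $\pi_*(-\wedge X)$ and $H_*(-)$ to $\Phi$, and use (b).
\end{proof}

For $E=MU_{(p)}$, Corollary~\ref{cor:unique} identifies $B$ with $BP$,
and we recover its familiar description as a quotient of $MU_{(p)}$.

\section{The Thom spectrum $\MSp$}\label{sec:MSp}

Now let $p=2$. We write $\MSp$ for the $2$-local spectrum, and
$\Omega^{Sp}_*$ for the unlocalised cobordism ring of manifolds with an
$Sp$-structure on the stable normal bundle.

We recall some standard facts; see~\cite{Stong}
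and~\cite[chapter~16]{Switzer}. Let $\omega\in\MSp^4(\HP^\infty)$ be the
canonical orientation, and let $\beta_i\in H_{4i}(\HP^\infty)$ be the
non-zero class. Then
\[
H_*(\MSp)=\F_2[b_1,b_2,\ldots],\qquad
b_i=\omega_*\beta_{i+1}\in H_{4i}(\MSp),\qquad b_0=1.
\]
The $\beta_i$ lift to $\MSp_*(\HP^\infty)$, so the $b_i$ lift to
$\MSp_*(\MSp)$. Therefore $\MSp$ is $\MSp$-free, and all the preceding
results apply to it.

The map $\MSp\lra MO$ identifies $H_*(\MSp)$ with the subring of fourth
powers in $H_*(MO)$, and the Hurewicz homomorphism embeds
$\N_*=\pi_*MO$ in $H_*(MO)$. Hence there is an isomorphism of rings
\begin{equation}\label{eq:image}
\Sph_*(\MSp)\cong\im(\Omega^{Sp}_*\lra\N_*).
\end{equation}

\medskip
\noindent\textbf{The splitting.}
Roush~\cite{Roush} showed that the image in~\eqref{eq:image} contains
all sixteenth powers. Together with Theorem~\ref{thm:ring}, this already
gives infinitely many summands of $\MSp$. To list them we use the exact
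description of the image. Let $I$ be the set of positive integers which
are not of the form $2^k-1$, and for $r\in I$ set
\[
e(r)=
\begin{cases}
2&\text{if $r$ is even and is not a power of $2$},\\
4&\text{otherwise}.
\end{cases}
\]

\begin{theorem}[Floyd \cite{Floyd}, Kochman \cite{Kochman}]\label{thm:FK}
There are polynomial generators $z_r\in\N_r$ $(r\in I)$ of $\N_*$ such
that
\[
\im(\Omega^{Sp}_*\lra\N_*)=\F_2[z_r^{4e(r)}:r\in I].
\]
\end{theorem}

Floyd proved that the image is contained in this ring, and Kochman
proved equality; see also the account in~\cite[section~5]{BGR}. Choose
$x_r\in\Omega^{Sp}_{4re(r)}$ mapping to $z_r^{4e(r)}$, and let
$j\colon\BQ\lra\MSp$ be a core.

\begin{theorem}\label{thm:main}
The spectrum $\BQ$ has the following properties.
\begin{enumerate}
\item[(a)] Multiplication by the monomials in the $x_r$ gives an
equivalence
\[
\bigvee_\alpha\Sigma^{|\alpha|}\BQ\xrightarrow{\ \simeq\ }\MSp.
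\]
\item[(b)] $\BQ$ is indecomposable and minimal atomic, and up to
equivalence it is the domain of every core of $\MSp$. Every retract of
$\MSp$ is a wedge of suspensions of $\BQ$. Any decomposition of $\MSp$
into indecomposables has the same summands and multiplicities as the one
in \textup{(a)}.
\item[(c)] $\BQ$ is a commutative ring spectrum, the projection
$q\colon\MSp\lra\BQ$ is a ring map, and
$\BQ_*\cong\MSp_*/(x_r:r\in I)$. For every spectrum $X$ there is a
natural isomorphism of $\Z_{(2)}[x_r:r\in I]$-modules
\[
\MSp_*(X)\cong\Z_{(2)}[x_r:r\in I]\otimes\BQ_*(X).
\]
\item[(d)] As a comodule algebra over the dual Steenrod algebra
$\mathcal{A}_*=\F_2[\zeta_1,\zeta_2,\ldots]$,
\[
H_*(\BQ)\cong\F_2[\zeta_1^4,\zeta_2^4,\ldots]\otimes
\bigotimes_{r\in I}\F_2[w_r]/(w_r^{e(r)}),
\]
where $w_r$ is primitive of degree $4r$.
\end{enumerate}
\end{theorem}
\begin{proof}
By~\eqref{eq:image} and Theorem~\ref{thm:FK}, the $h(x_r)$ are
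polynomial generators of $\Sph_*(\MSp)$. So (a) and (c) follow from
Theorem~\ref{thm:ring}, and (b) follows from Theorem~\ref{thm:classify}
and Corollary~\ref{cor:unique}.

The multiplicative splitting of $MO$ in~\cite{Quillen} gives an
isomorphism of comodule algebras $H_*(MO)\cong\mathcal{A}_*\otimes\N_*$,
under which the Hurewicz image is $1\otimes\N_*$. Taking fourth powers
and writing $w_r=z_r^4$, we obtain
\[
H_*(\MSp)\cong\F_2[\zeta_1^4,\zeta_2^4,\ldots]\otimes\F_2[w_r:r\in I],
\qquad h(x_r)=w_r^{e(r)}.
\]
Now (d) follows from Theorem~\ref{thm:ring}(c).
\end{proof}

The generators of degree at most $96$ are
$x_2,x_6,x_4,x_5,x_{10},x_{12}$, in degrees $32,48,64,80,80,96$. This
gives the summands displayed in the Introduction. The cells of $\BQ$ lie
in dimensions divisible by~$4$, they are attached as in
Proposition~\ref{prop:cells}, and they are counted by the series
\[
\sum_{k\geq0}\dim H_{4k}(\BQ)\,t^k
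=\prod_{r\in I}(1-t^{re(r)})\prod_{i\geq1}(1-t^i)^{-1}.
\]

\begin{remark}
If $X$ is $\MSp$-free, the ring map $q$ shows that $X$ is also
$\BQ$-free. By Lemma~\ref{lem:UCT}, $\BQ_*(X)$ is then a free
$\BQ_*$-module. In particular $\BQ_*(\BQ)$ is free over $\BQ_*$.
\end{remark}

\medskip
\noindent\textbf{Cancellation in the cobordism ring.}
Although $\Omega^{Sp}_*$ has a great deal of torsion, we obtain a large
supply of elements which can be cancelled. We use the classical facts
that each $\Omega^{Sp}_n$ is finitely generated and that
$\Omega^{Sp}_*[1/2]$ is a polynomial ring over $\Z[1/2]$;
see~\cite{Stong}.

\begin{theorem}\label{thm:cancel}
For $y\in\Omega^{Sp}_n$ the following are equivalent:
\begin{enumerate}
\item[(a)] $y$ has a non-zero Stiefel--Whitney number;
\item[(b)] $y\colon\Sigma^n\MSp\lra\MSp$ has a left inverse;
\item[(c)] $y$ acts injectively on $\MSp_*(X)$ for every spectrum $X$.
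\end{enumerate}
If these hold, then $y$ is not a zero divisor in $\Omega^{Sp}_*$.
\end{theorem}
\begin{proof}
By~\eqref{eq:image}, condition (a) says that $h(y)\neq0$. Since
$H_*(\MSp)$ is an integral domain, Proposition~\ref{prop:mono} shows
that (a) implies (b). Clearly (b) implies (c), and taking $X=H\F_2$
shows that (c) implies (a).

Suppose that these conditions hold and that $yw=0$ in $\Omega^{Sp}_*$.
By (c), $w$ vanishes after localisation at $2$. The Hurewicz image of
$y$ in the torsion free group $H_n(\MSp;\Z_{(2)})$ is non-zero, so $y$
has infinite order. As $\Omega^{Sp}_*[1/2]$ is an integral domain, $w$
also vanishes after inverting~$2$. Therefore $w=0$.
\end{proof}

\begin{corollary}
For all $n$ and all $k\geq2$, the group $\Omega^{Sp}_n$ is isomorphic to
a direct summand of $\Omega^{Sp}_{n+16k}$.
\end{corollary}
\begin{proof}
Some monomial in $x_2$ and $x_6$ has degree $16k$, so
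Theorem~\ref{thm:cancel}(b) gives the statement after localisation
at~$2$. This suffices, since the groups are finitely generated and have
no odd torsion.
\end{proof}

\medskip
\noindent\textbf{The absence of a Quillen idempotent.}
For $BP$, both the projection from $MU_{(p)}$ and the inclusion can be
chosen multiplicative. Here the analogy stops. The reason is that, by
Floyd's half of Theorem~\ref{thm:FK}, every spherical class in
$H_*(\MSp)$ is a square. This observation was used
in~\cite[section~5]{BGR} to prove that $\MSp$ is minimal atomic as a
commutative $S$-algebra. We apply it to maps which are only
multiplicative up to homotopy.

\begin{proposition}\label{prop:noidem}
Let $f\colon T\lra\MSp$ be a map of ring spectra, and suppose that there
is a map of spectra $g\colon\MSp\lra T$ with $fg\eta=\eta$. Then $f$ is
surjective on $H_*(-)$. Consequently every ring map $\MSp\lra\MSp$ is an
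equivalence, and no ring spectrum structure on $\BQ$ makes $j$ a ring
map.
\end{proposition}
\begin{proof}
In $\MSp^*(\HP^\infty)=\MSp^*[[\omega]]$ we may write
\[
fg\omega=\sum_{k\geq0}a_k\omega^{k+1},\qquad
a_k\in\pi_{4k}\MSp,\quad a_0=1.
\]
Put $b(t)=\sum_{i\geq0}b_it^{i+1}$. The diagonal of $\HP^\infty$ sends
$\beta_i$ to $\sum_l\beta_l\otimes\beta_{i-l}$, so evaluating on
homology gives
\[
\sum_{i\geq0}f_*g_*(b_i)\,t^{i+1}=\sum_{k\geq0}h(a_k)\,b(t)^{k+1}.
\]
For $k>0$ the class $h(a_k)$ is a square of positive degree. Hence
$f_*g_*(b_i)\equiv b_i$ modulo decomposables. The image of $f_*$ is a
subring containing these elements, so it is all of $H_*(\MSp)$.

Taking $T=\MSp$ and $g=1$, we see that a multiplicative self map is
surjective on homology; by finite type it is an equivalence. If $j$ were
a ring map, we could take $g=q$ and conclude that $j_*$ is surjective,
contrary to Theorem~\ref{thm:main}(a).
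\end{proof}

\section*{Concluding remarks}

Theorem~\ref{thm:main} reduces the additive calculation of $2$-local
symplectic bordism to that of $\BQ_*(-)$, and shows that no further
reduction by splitting is possible. It does not calculate $\BQ_*$, which
agrees with $\MSp_*$ below degree~$32$. The spectrum $\BQ$ is
independent of all choices, but the construction of its product uses the
elements $x_r$ and takes place in the homotopy category. We do not know
whether these elements can be chosen so that $q$ refines to a map of
$A_\infty$ ring spectra.

\begin{thebibliography}{99}

\bibitem{Adams}
J.~F. Adams, \emph{Stable Homotopy and Generalised Homology},
University of Chicago Press, 1974.

\bibitem{ABP}
D.~W. Anderson, E.~H. Brown and F.~P. Peterson,
\emph{The structure of the Spin cobordism ring},
Ann. of Math. \textbf{86} (1967), 271--298.

\bibitem{BGR}
A.~Baker, H.~Gilmour and P.~Reinhard,
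\emph{Topological Andr\'e-Quillen homology for cellular commutative
$S$-algebras}, Abh. Math. Semin. Univ. Hambg. \textbf{78} (2008),
27--50; arXiv:0708.2041.

\bibitem{BM}
A.~Baker and J.~P. May, \emph{Minimal atomic complexes},
Topology \textbf{43} (2004), 645--665.

\bibitem{Boardman}
J.~M. Boardman, \emph{Splittings of $MU$ and other spectra},
in: Geometric Applications of Homotopy Theory II,
Lecture Notes in Math. \textbf{658}, Springer, 1978.

\bibitem{Botvinnik}
B.~I. Botvinnik, \emph{Manifolds with Singularities and the
Adams--Novikov Spectral Sequence}, London Math. Soc. Lecture Note Ser.
\textbf{170}, Cambridge University Press, 1992.

\bibitem{BP}
E.~H. Brown and F.~P. Peterson, \emph{A spectrum whose $Z_p$ cohomology
is the algebra of reduced $p$th powers},
Topology \textbf{5} (1966), 149--154.

\bibitem{Floyd}
E.~E. Floyd, \emph{Stiefel-Whitney numbers of quaternionic and related
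manifolds}, Trans. Amer. Math. Soc. \textbf{155} (1971), 77--94.

\bibitem{HKM}
P.~Hu, I.~Kriz and J.~P. May, \emph{Cores of spaces, spectra, and
$E_\infty$ ring spectra}, Homology Homotopy Appl. \textbf{3} (2001),
341--354.

\bibitem{Kochman}
S.~O. Kochman, \emph{The symplectic cobordism ring I, II},
Mem. Amer. Math. Soc. \textbf{24} (1980), no.~228, and \textbf{40}
(1982), no.~271.

\bibitem{Pengelley}
D.~J. Pengelley, \emph{The homotopy type of $MSU$},
Amer. J. Math. \textbf{104} (1982), 1101--1123.

\bibitem{Priddy}
S.~Priddy, \emph{A cellular construction of $BP$ and other irreducible
spectra}, Math. Z. \textbf{173} (1980), 29--34.

\bibitem{Quillen}
D.~Quillen, \emph{On the formal group laws of unoriented and complex
cobordism theory}, Bull. Amer. Math. Soc. \textbf{75} (1969),
1293--1298.

\bibitem{Ray}
N.~Ray, \emph{Indecomposables in $\mathrm{Tors}\,MSp_*$},
Topology \textbf{10} (1971), 261--270.

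\bibitem{Roush}
F.~W. Roush, \emph{On the image of symplectic cobordism in unoriented
cobordism}, Proc. Amer. Math. Soc. \textbf{38} (1973), 647--652.

\bibitem{Stong}
R.~E. Stong, \emph{Notes on Cobordism Theory},
Princeton University Press, 1968.

\bibitem{Switzer}
R.~M. Switzer, \emph{Algebraic Topology: Homotopy and Homology},
Springer, 1975.

\bibitem{Vasconcelos}
W.~V. Vasconcelos, \emph{Annihilators of modules with a finite free
resolution}, Proc. Amer. Math. Soc. \textbf{29} (1971), 440--442.

\end{thebibliography}

\end{document}
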